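% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification=1200
\NoBlackBoxes
\define\lust{\operatorname{lust}}
\define\tr{\operatorname{tr}}

\topmatter
\title On the unconditional constants of subspaces of $L^1$
\endtitle
\abstract
By a theorem of Lewis, an $n$-dimensional subspace of $L^p$, $1\leq p<2$,
has a basis whose unconditional constant is at most $n^{\frac1p-\frac12}$.
We show that this exponent cannot be improved, not even for the constant of
local unconditional structure. More generally, in every Banach space of cotype 2
the largest unconditional constant of a subspace of dimension at most $n$ equals,
up to a factor $n^{o(1)}$, the largest distance of such a subspace to a Hilbert
space. In an arbitrary Banach space it is at least the square root of that distance,
up to the same factor.
\endabstract
\endtopmatter

\document

All spaces are real. The constant of local unconditional structure $\lust(X)$ of a
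finite dimensional normed space $X\neq\{0\}$ is the infimum of $\|A\|\|B\|$ over all
factorizations $id_X=BA$ through finite dimensional spaces with a
1-unconditional basis [G--L]. It is a lower bound for the unconditional constant of
every basis of $X$, and for the Banach--Mazur distance of $X$ to every space with a
1-unconditional basis. In particular $1\leq\lust(X)\leq d(X)$, where $d(X)$ is the
distance of $X$ to the Euclidean space of the same dimension.

If $K>\lust(X)$, then there are finitely many $f_\nu\in X^*$ and $y_\nu\in X$ such
that for all $x\in X$ and $\varphi\in X^*$
$$
x=\sum_\nu f_\nu(x)y_\nu \qquad\text{and}\qquad
\sum_\nu|f_\nu(x)||\varphi(y_\nu)|\leq K\|x\|\|\varphi\| . \tag 1
$$
Indeed, we may take $f_\nu=A^*e_\nu^*$ and $y_\nu=Be_\nu$. The letters $c,C$
denote positive absolute constants that may change from line to line, and for
$n\geq3$ we put
$$
\lambda(n)=\sqrt{\log n\,\log\log n}.
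$$
Thus $e^{C\lambda(n)}=n^{o(1)}$.

The subspaces of $L^1$ with a symmetric basis are averages of 2-concave Orlicz
spaces [K--S], and every 2-concave Orlicz space occurs [B--D, S]. We ask how far
a general subspace of $L^1$ can be from all spaces with a symmetric or merely an
unconditional basis.

Lewis [L] showed that $d(X)\leq n^{|\frac1p-\frac12|}$ for every $n$-dimensional
subspace $X$ of $L^p$. For $p>2$, Figiel, Kwapie\'n and Pe\l czy\'nski [F--K--P] found
subspaces for which $\lust(X)$ has this order. They estimate the Gordon--Lewis
constant. For $p<2$ this is of no use, because that constant, taken for operators into
Hilbert space, stays bounded on the subspaces of $L^p$ (see the survey [J--S]).
Subspaces of $L^p$, $p<2$, without local unconditional structure were
found by Ketonen [Ke] and Borzyszkowski [Bo], who refined a method of [J--L--S].
Komorowski and Tomczak-Jaegermann [K--T] carried it over to large classes of
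spaces. These arguments use decompositions into two dimensional spaces. As far as
we know, the right power of $n$ had not been found for any $p<2$. We determine it by a
different construction.

\proclaim{\smc Theorem 1}
For every $n\geq3$ there is a subspace $X_n\neq\{0\}$ of $\Bbb R^n$ with the following
property. If $t>0$ and a norm on $\Bbb R^n$ satisfies
$$
t\|x\|_1\leq\|x\|\leq\|x\|_1\qquad\text{for all } x\in\Bbb R^n, \tag 2
$$
then
$$
\lust(X_n,\|\cdot\|)\geq e^{-C\lambda(n)}\,t\sqrt n .
$$
\endproclaim

\proclaim{\smc Corollary 2}
Let $1\leq p<2$ and $n\geq 3$. Then $l^p$ has an $n$-dimensional subspace $X$ with
$$
\lust(X)\geq e^{-C\lambda(n)}\,n^{\frac1p-\frac12}.
$$
\endproclaim

So the largest constant of local unconditional structure and the largest
unconditional basis constant of an $n$-dimensional subspace of $L^p$ are both
$n^{\frac1p-\frac12-o(1)}$. For $p=1$ the exponent is the largest that any
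$n$-dimensional space can have. Therefore the gap between the Gordon--Lewis constant and
$\lust$ can have the extremal order $n^{\frac12-o(1)}$. For the
finite dimensional Kalton--Peck spaces this gap is of order $\log n$ [G--J--M--R].

The same subspace $X_n$ serves for all 2-concave Orlicz spaces. Recall that an Orlicz
function $M$ is 2-concave if $M(\sqrt s)$ is concave. By $l^M_n$ we denote $\Bbb R^n$
with the norm whose unit ball is $\{x:\sum_i M(x_i)\leq1\}$.

\proclaim{\smc Corollary 3}
Let $M$ be a 2-concave Orlicz function with $M(1)=1$, let $n\geq3$, and put
$D=(\sqrt n\,M^{-1}(\frac1n))^{-1}$. Then
$$
e^{-C\lambda(n)}D\leq\sup_{X\subset l^M_n}\lust(X)\leq d(l^M_n)\leq D .
$$
\endproclaim

In fact, no basis is needed in the surrounding space. For a normed space $Y\neq\{0\}$
let $u_n(Y)$ and $d_n(Y)$ be the suprema of $\lust(X)$ and $d(X)$ over the subspaces
$X$ of $Y$ with $1\leq\dim X\leq n$. Let $\tau_n(Y)$ and $\kappa_n(Y)$ be the least
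constants such that for all $x_1,\dots,x_n\in Y$
$$
\frac1{\kappa_n(Y)}\Big(\sum_{i=1}^n\|x_i\|^2\Big)^{\frac12}\leq
\Big(\Bbb E\Big\|\sum_{i=1}^n\gamma_ix_i\Big\|^2\Big)^{\frac12}\leq
\tau_n(Y)\Big(\sum_{i=1}^n\|x_i\|^2\Big)^{\frac12}.
$$
Here and below the $\gamma$'s are independent standard Gaussian variables.

\proclaim{\smc Theorem 4}
For every normed space $Y\neq\{0\}$ and every $n\geq3$ we have
$$
\tau_n(Y)\leq e^{C\lambda(n)}u_n(Y) \tag 3
$$
and
$$
u_n(Y)\leq d_n(Y)\leq e^{C\lambda(n)}\,u_n(Y)\min\{\kappa_n(Y),u_n(Y)\}. \tag 4
$$
\endproclaim

If $Y$ has cotype 2, for instance if $Y$ is any subspace of $L^1$, then $\kappa_n(Y)$ is
bounded, and $u_n(Y)$ and $d_n(Y)$ agree up to a factor $n^{o(1)}$. We do not know whether
the factor $e^{-C\lambda(n)}$ in Corollary 2 can be replaced by a constant.

The space $X_n$ is the space of syndromes of a real tensor product code. The main step
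of the proof is Lemma 7. It is a weighted real analogue of the product expansion
of codes studied by Kalachev and Panteleev [K--P], and our admissible weights were
suggested by their $\varepsilon$-closed sets. The passage from pairs of subspaces to
$k$ subspaces in its proof is a familiar device from work on spectral gaps, see e.g. [Kas].
Lemma 5 is a form of the theorem of Kashin [Ka].

\proclaim{\smc Lemma 5}
There is an absolute constant $0<c_0<\frac12$ such that the following holds. Let $k\geq2$ and
$q\geq k/c_0$ be integers, and put $\alpha=c_0k^{-3}$ and $\eta=\frac1{8k}$. Then there is an
orthogonal projection $P$ of $\Bbb R^q$ onto a subspace $F$ of dimension $\delta q$
such that

(i) $c_0/k\leq\delta\leq\frac12$;

(ii) all entries of the matrix $P-\delta I$ have absolute value at most
$c_0^{-1}\sqrt{\log q/q}$;

(iii) if a function $w$ on $\{1,\dots,q\}$ has mean 1 and $w\geq1-\alpha$, then
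for all $z\in F$
$$
\sum_{a=1}^q\Big|\frac1{w(a)}-1\Big|\,z(a)^2\leq\eta\sum_{a=1}^qz(a)^2 .
$$
\endproclaim

We fix $k,q$ and $P$ as in Lemma 5. Let $\Omega=\{1,\dots,q\}^k$ and $N=q^k$. We identify
$\Bbb R^\Omega$ with the $k$-fold tensor power of $\Bbb R^q$ and write
$\langle\cdot,\cdot\rangle$ for its standard scalar product. Let $P_j$ be the operator $P$
acting in the $j$-th variable, and let $U_j$ be its range. So $U_j$ consists of the
functions whose restriction to every line in direction $j$ belongs to $F$. The $P_j$ are
commuting orthogonal projections. Let $E_j$ be the average over the $j$-th variable and
$$
T=\prod_{j=1}^k\big(\alpha I+(1-\alpha)E_j\big).
$$
The matrix of $T$ is symmetric, its entries are positive, its diagonal entries are at least
$\alpha^k$, and its row sums are 1.

We call a function $w\:\Omega\to(0,\infty)$ admissible if $w\geq(1-\alpha)E_jw$ for
$j=1,\dots,k$, and we put
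$$
[f,g]_w=\sum_{\Omega}\frac{fg}{w},\qquad |f|_w^2=[f,f]_w .
$$

\proclaim{\smc Lemma 6}
Let $w$ be admissible and $i\neq j$. Let $g_i\in U_i$ and $g_j\in U_j$ satisfy
$[g_i-g_j,z]_w=0$ for all $z\in U_i\cap U_j$. Then
$$
[g_i,g_j]_w\geq-2\eta\big(|g_i|_w^2+|g_j|_w^2\big).
$$
\endproclaim

\proclaim{\smc Lemma 7}
For all $f\in U_1+\dots+U_k$ and all $x\in\Bbb R^\Omega$ we have
$$
|\langle f,x\rangle|\leq\sqrt2\,\alpha^{-\frac k2}\sum_{\omega\in\Omega}|f(\omega)|
\Big(\sum_{\omega'\in\Omega}\sum_{j=1}^kT(\omega,\omega')\,(P_jx)(\omega')^2\Big)^{\frac12}.
$$
\endproclaim

\demo{Proof of Lemma 5}
Let $c_1>0$ be a small absolute constant, and put
$$
\varepsilon^2=\frac1{24k},\qquad\beta=\frac{c_1}{k^2},\qquad
m=\Big\lfloor\frac{c_1q}k\Big\rfloor .
$$
The constant $c_0$ is chosen after $c_1$ and is small compared with it. Then (i) holds for
$\delta=m/q$. Let $F$ be the image of $\Bbb R^m$ under a random orthogonal map of $\Bbb R^q$.

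Let $S\subset\{1,\dots,q\}$ with $|S|\leq\beta q$. The function $z\mapsto\|1_Sz\|_2$ on the
unit sphere is 1-Lipschitz, and its mean is at most $\sqrt\beta\leq\varepsilon/4$. By
L\'evy's concentration inequality it exceeds $\varepsilon/2$ with probability at most
$2e^{-cq/k}$. There are at most $(e/\beta)^{\beta q}$ such sets $S$, and the sphere of
$\Bbb R^m$ has a $\frac12$-net with at most $5^m$ points. We have
$$
5^m(e/\beta)^{\beta q}\leq\exp\big(Cc_1\log(e/c_1)\,q/k\big).
$$
Therefore, if $c_1$ is small and $q/k$ is large, with probability greater than $\frac12$
$$
\sum_{a\in S}z(a)^2\leq\varepsilon^2\|z\|_2^2\qquad
\text{for all } z\in F \text{ and } |S|\leq\beta q. \tag 5
$$

For a fixed unit vector $y$ the variable $\|Py\|_2^2$ has mean $\delta$. By the same
inequality it deviates from $\delta$ by more than $s$ with probability at most
$2e^{-cqs^2}$. We use this with $s=C\sqrt{\log q/q}$ for the vectors $e_a$ and
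$(e_a\pm e_b)/\sqrt2$, $a\neq b$. By polarization, (ii) holds with probability greater than
$\frac12$. We fix $F$ satisfying (ii) and (5).

Let $w$ be as in (iii) and $S=\{w>1+\varepsilon^2\}$. The function $w-(1-\alpha)$ is
nonnegative, has mean $\alpha$, and exceeds $\varepsilon^2$ on $S$. Since
$\alpha\leq\beta\varepsilon^2$ we get $|S|\leq\beta q$. On $S$ we have
$|\frac1w-1|\leq1$, and outside $S$ we have $|\frac1w-1|\leq2\varepsilon^2$. By (5) the sum
in (iii) is at most $3\varepsilon^2\|z\|_2^2=\eta\|z\|_2^2$.
\qed
\enddemo

\demo{Proof of Lemma 6}
We split $\Omega$ into the planes on which all variables except the $i$-th and the $j$-th are
constant. The spaces $U_i$, $U_j$ and $U_i\cap U_j$ are direct sums over these planes, and both
sides of the asserted inequality are sums over these planes. So it is enough to consider
a single plane. All sums below are taken over this plane. We may assume that $i=1$, $j=2$ and,
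by homogeneity, that $w$ has mean 1 on the plane.

For $l=1,2$ we put
$$
w_l=E_lw,\qquad h_l=\frac{g_l}{w_l},\qquad A_l^2=\sum\frac{g_l^2}{w_l}.
$$
The function $w_l$ does not depend on the $l$-th variable, so that $h_l\in U_l$. Both $w_1$ and
$w_2$ have mean 1. We have $w_2=E_2w\geq(1-\alpha)E_2E_1w=1-\alpha$, and in the same way
$w_1\geq1-\alpha$.

We apply Lemma 5(iii) to $w/w_l$ on each line in direction $l$ and get
$$
\sum\Big|\frac1w-\frac1{w_l}\Big|\,g^2\leq\eta\sum\frac{g^2}{w_l}\qquad
\text{for all } g\in U_l. \tag 6
$$
Next we apply it to $w_2$ on the lines in direction 1, and to $w_1$ on the lines in
direction 2. This gives
$$
\sum\Big|\frac1{w_l}-\frac1{w_1w_2}\Big|\,g^2\leq\eta\sum\frac{g^2}{w_l}\qquad
\text{for all } g\in U_l. \tag 7
$$
By (6) and (7) we have $\sum|\frac1w-\frac1{w_1w_2}|g_l^2\leq2\eta A_l^2$ for $l=1,2$.
Thus, by the Cauchy--Schwarz inequality,
$$
\big|[g_1,g_2]_w-\langle h_1,h_2\rangle\big|\leq2\eta A_1A_2. \tag 8
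$$

Let $z\in U_1\cap U_2$. We use (6) for $g_l$ and for $z$. Since $w_l\geq\frac12$ we obtain
$$
\big|[g_l,z]_w-\langle h_l,z\rangle\big|\leq
\sum\Big|\frac1w-\frac1{w_l}\Big||g_l||z|\leq\sqrt2\,\eta A_l\|z\|_2 .
$$
The orthogonal projection onto $U_1\cap U_2$ is $Q=P_1P_2$. Since $[g_1,z]_w=[g_2,z]_w$ for
all such $z$, it follows that
$$
\|Qh_1-Qh_2\|_2\leq\sqrt2\,\eta(A_1+A_2).
$$
Because of $h_l=P_lh_l$ we get
$$
\langle h_1,h_2\rangle=\langle Qh_1,Qh_2\rangle\geq-\tfrac14\|Qh_1-Qh_2\|_2^2
\geq-\eta^2(A_1^2+A_2^2).
$$
Together with (8) this gives $[g_1,g_2]_w\geq-\eta(1+\eta)(A_1^2+A_2^2)$. By (6) we have
$(1-\eta)A_l^2\leq|g_l|_w^2$. Since $\frac{1+\eta}{1-\eta}\leq2$ the lemma follows.
\qed
\enddemo

\demo{Proof of Lemma 7}
Let $G=\sum_j(P_jx)^2$ and $h=(TG)^{\frac12}$. If $f=0$ or $G=0$, then $\langle f,x\rangle=0$.
Otherwise $h$ is strictly positive, and so is
$$
w=T\Big(\frac{|f|}h\Big).
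$$
The factors of $T$ commute. So for each $j$ there is a function $w'\geq0$ with
$w=\alpha w'+(1-\alpha)E_jw'$. Then $E_jw=E_jw'$, which shows that $w$ is admissible. Since
$w\geq\alpha^k|f|/h$ and $T$ is symmetric, we have
$$
|f|_w^2\leq\alpha^{-k}\sum_\Omega|f|h\qquad\text{and}\qquad
\sum_\Omega wG=\sum_\Omega\frac{|f|}h\,TG=\sum_\Omega|f|h. \tag 9
$$

Among all representations $f=g_1+\dots+g_k$ with $g_j\in U_j$ we choose one for which
$\sum_j|g_j|_w^2$ is minimal. For $i\neq j$ and $z\in U_i\cap U_j$ we may add any multiple
of $z$ to $g_i$ and subtract it from $g_j$. Therefore $[g_i-g_j,z]_w=0$, and Lemma 6 gives
$$
|f|_w^2=\sum_{j}|g_j|_w^2+2\sum_{i<j}[g_i,g_j]_w
\geq\big(1-4\eta(k-1)\big)\sum_j|g_j|_w^2\geq\frac12\sum_j|g_j|_w^2 .
$$
Thus we get
$$
|\langle f,x\rangle|=\Big|\sum_j\langle g_j,P_jx\rangle\Big|
\leq\Big(\sum_j|g_j|_w^2\Big)^{\frac12}\Big(\sum_\Omega wG\Big)^{\frac12}
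\leq\sqrt2\,|f|_w\Big(\sum_\Omega wG\Big)^{\frac12}.
$$
By (9) the last expression is at most $\sqrt2\,\alpha^{-\frac k2}\sum_\Omega|f|h$.
\qed
\enddemo

\demo{Proof of Theorem 1}
Let $k$ and $q$ be as in Lemma 5 with $kN=kq^k\leq n$. They are specified at the end. We identify
the span of the first $kN$ unit vectors of $\Bbb R^n$ with $(\Bbb R^\Omega)^k$, and we write
its elements as $y=(y(\omega,j))$ with $\omega\in\Omega$ and $1\leq j\leq k$. We define
$$
Hx=(P_1x,\dots,P_kx),\qquad X=X_n=H(\Bbb R^\Omega).
$$
The kernel of $H$ is $R=F^\perp\otimes\dots\otimes F^\perp$, and $R^\perp=U_1+\dots+U_k$.

Let a norm with (2) be given, let $K>\lust(X)$, and choose $f_\nu$ and $y_\nu$ as in (1).
The vector $P_je_\omega$ is supported by one line and has Euclidean norm at most 1. Therefore
$$
\|He_\omega\|\leq\|He_\omega\|_1\leq k\sqrt q. \tag 10
$$

We consider the operator
$$
W=(P-\delta I)\otimes\dots\otimes(P-\delta I)
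$$
on $\Bbb R^\Omega$ and the operator $V=W\oplus\dots\oplus W$ on $(\Bbb R^\Omega)^k$. By
Lemma 5(ii) all entries of $W$ have absolute value at most
$$
\mu=\frac{(c_0^{-1}\sqrt{\log q})^k}{\sqrt N}.
$$
Since $W$ commutes with each $P_j$ we have $VH=HW$. So $V$ maps $X$ into itself, and
$V|_X$ is similar to the operator that $W$ induces on $\Bbb R^\Omega/R$. We have $\tr W=0$
because $\tr(P-\delta I)=0$. On $R$ the operator $W$ is multiplication by $(-\delta)^k$, and
$\dim R=(1-\delta)^kN$. By the first part of (1) we get
$$
\delta^k(1-\delta)^kN=|\tr(V|_X)|\leq\sum_\nu|f_\nu(Vy_\nu)|. \tag 11
$$

For each $\omega\in\Omega$ we define a random functional on $(\Bbb R^\Omega)^k$ by
$$
\varphi_\omega(y)=\sum_{\omega'\in\Omega}\sum_{j=1}^k
\gamma_{\omega',j}\sqrt{T(\omega,\omega')}\,(Vy)(\omega',j).
$$
Its coefficient at the coordinate $(\omega'',j)$ is a centered Gaussian variable with variance
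$$
\sum_{\omega'}T(\omega,\omega')W(\omega',\omega'')^2\leq\mu^2 .
$$
By (2) the norm of a functional on $X$ is at most $1/t$ times the largest absolute value of
its coefficients. The usual estimate for the maximum of $kN$ Gaussian variables, which does
not require independence, gives
$$
\Bbb E\|\varphi_\omega\|_{X^*}\leq\frac\mu t\sqrt{2\log(2kN)}. \tag 12
$$

Now let $f\in X^*$ and $y=Hx\in X$. The function $\tilde f(\omega)=f(He_\omega)$ is orthogonal
to $R$, so that $\tilde f\in U_1+\dots+U_k$. We have $f(Vy)=\langle\tilde f,Wx\rangle$ and
$(P_jWx)(\omega')=(Vy)(\omega',j)$. We apply Lemma 7 to $\tilde f$ and $Wx$ and obtain
$$
\split
|f(Vy)|&\leq\sqrt2\,\alpha^{-\frac k2}\sum_{\omega}|f(He_\omega)|
\Big(\sum_{\omega',j}T(\omega,\omega')(Vy)(\omega',j)^2\Big)^{\frac12}\\
&=\sqrt\pi\,\alpha^{-\frac k2}\sum_{\omega}|f(He_\omega)|\ \Bbb E|\varphi_\omega(y)|.
\endsplit
$$
We insert this into (11) and use the second part of (1), and then (10) and (12):
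$$
\split
\delta^k(1-\delta)^kN
&\leq\sqrt\pi\,\alpha^{-\frac k2}\sum_\omega\Bbb E\sum_\nu
|f_\nu(He_\omega)||\varphi_\omega(y_\nu)|\\
&\leq\sqrt\pi\,\alpha^{-\frac k2}\,N\,K\,k\sqrt q\ \frac\mu t\sqrt{2\log(2kN)}.
\endsplit
$$
We have $\delta(1-\delta)\geq c_0/(2k)$ and $\alpha=c_0k^{-3}$. Therefore
$$
\lust(X)\geq t\sqrt N\,\Big(\frac c{k^3\log q}\Big)^k\frac1{k\sqrt{2\pi q\log(2n)}}. \tag 13
$$

For large $n$ we choose
$$
k=\Big\lceil\sqrt{\frac{\log n}{\log\log n}}\Big\rceil,\qquad
q=\Big\lfloor\Big(\frac nk\Big)^{\frac1k}\Big\rfloor .
$$
Then $\log q\leq\lambda(n)$ and $\log q/\lambda(n)\to1$, so that $k\geq2$ and $q\geq k/c_0$.
Moreover, $2^{-k}n\leq kN\leq n$ and $k\log(k^3\log q)\leq C\lambda(n)$. Thus (13) gives the
assertion. For the finitely many remaining $n$ any one dimensional subspace will do after
$C$ is increased, because $t\leq1$ and $\lambda(n)\geq\lambda(3)>0$.
\qed
\enddemo

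\demo{Proof of Corollary 2}
The norm of $l^p$ satisfies (2) with $t=n^{\frac1p-1}$. Let $X$ be the $l^p$-sum of $X_n$ and the
span of $n-\dim X_n$ further unit vectors. There is a projection of norm 1 from $X$ onto $X_n$,
and so $\lust(X)\geq\lust(X_n)$.
\qed
\enddemo

\demo{Proof of Corollary 3}
The unit vectors have norm 1, and $(1,\dots,1)$ has norm $D\sqrt n$. By averaging
$(|x_i|)_{i=1}^n$ over all permutations we see that (2) holds with $t=D/\sqrt n$. So the left hand
inequality follows from Theorem 1. Since $M(\sqrt s)$ is concave we have $M(s)\geq s^2$ for
$|s|\leq1$, and $\sum_iM(x_i)\leq nM(\|x\|_2/\sqrt n)$. Therefore
$\|x\|_2\leq\|x\|_M\leq D\|x\|_2$.
\qed
\enddemo

For Theorem 4 we need two known results. The first is the sharp form of Elton's theorem.
It is proved in [M--V] with a smaller power of the logarithm.

\proclaim{\smc Lemma 8}[M--V]
Let $x_1,\dots,x_r$ be vectors in the unit ball of a normed space with
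$\Bbb E\|\sum_{i=1}^r\gamma_ix_i\|\geq\theta r$, where $\theta>0$. Then there are a set
$\sigma\subset\{1,\dots,r\}$ and a number $t$ with $c\theta\leq t\leq1$ such that
$t\sqrt{|\sigma|}\log^3(2/t)\geq c\theta\sqrt r$ and, for all real $a_i$,
$$
\Big\|\sum_{i\in\sigma}a_ix_i\Big\|\geq t\sum_{i\in\sigma}|a_i| .
$$
\endproclaim

\proclaim{\smc Lemma 9}[Ba, S--T]
Let $b_1,\dots,b_n\in\Bbb R^r$ satisfy $\sum_i\langle b_i,a\rangle^2=\|a\|_2^2$ for all
$a\in\Bbb R^r$. Then there is a subspace $E$ of $\Bbb R^r$ with $\dim E\geq r/2$ such that
for all $a\in E$
$$
\sum_{i=1}^n\|b_i\|_2\,|\langle b_i,a\rangle|\geq c\sqrt r\,\|a\|_2 .
$$
\endproclaim

Indeed, the left hand side in Lemma 9 is a norm that is at most $\sqrt r\|a\|_2$. By [Ba] the
volume of its unit ball is at most $2^r/r!$. So the volume ratio theorem of [S--T] applies.

\demo{Proof of Theorem 4}
We omit $Y$ from the notation. We first prove (3). Since $u_n\geq1$ we may assume that $\tau_n$
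exceeds a large absolute constant. By the equivalence of Gaussian moments there are
$x_1,\dots,x_n\in Y$ with
$$
\sum_i\|x_i\|^2=1\qquad\text{and}\qquad\Bbb E\Big\|\sum_i\gamma_ix_i\Big\|\geq c\tau_n .
$$
The vectors of norm at most $1/n$ contribute at most 1 to this expectation. The indices of the
others lie in the sets $I_l=\{i:2^{-l-1}<\|x_i\|\leq2^{-l}\}$ with $0\leq l\leq\log_2n$, and
$|I_l|\leq4^{l+1}$. So for some $l$, with $r=|I_l|$,
$$
\theta r:=\Bbb E\Big\|\sum_{i\in I_l}\gamma_i2^lx_i\Big\|\geq\frac{c\,\tau_n\sqrt r}{\log n}.
$$
The vectors $2^lx_i$, $i\in I_l$, have norms between $\frac12$ and 1. In particular
$\theta\geq c/n$. Lemma 8 gives a set $\sigma\subset I_l$ and a number $t\geq c/n$ with
$$
t\sqrt{|\sigma|}\geq\frac{c\,\tau_n}{\log^4n}
$$
such that the norm $a\mapsto\|\sum_{i\in\sigma}a_i2^lx_i\|$ on $\Bbb R^\sigma$ satisfies (2).
If $|\sigma|\leq2$, then $\tau_n\leq C\log^4n$. Otherwise Theorem 1 shows that
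$u_n\geq e^{-C\lambda(n)}t\sqrt{|\sigma|}$, since $\lambda$ is increasing. In both cases we get (3).

Next we show that
$$
\kappa_n\leq Cu_n\log n. \tag 14
$$
This part follows the classical Gordon--Lewis method of [F--K--P] and [F--J]. We choose
$x_1,\dots,x_n\in Y$ with
$$
\sum_i\|x_i\|^2=1\qquad\text{and}\qquad\Bbb E\Big\|\sum_i\gamma_ix_i\Big\|\leq\frac2{\kappa_n},
$$
and $\psi_i\in Y^*$ with $\|\psi_i\|=\|x_i\|$ and $\psi_i(x_i)=\|x_i\|^2$. We define
$A\:\Bbb R^n\to Y$ by $Ae_i=x_i$ and $B\:Y\to\Bbb R^n$ by $By=(\psi_i(y))_{i=1}^n$. Since
$\tr BA=1$, the singular values of $BA$ have sum at least 1. So for some $r$ the $r$-th
largest of them is at least
$$
s=\frac1{r(1+\log n)}.
$$
By the singular value decomposition there is a Euclidean contraction $S\:\Bbb R^r\to\Bbb R^n$
such that $s^{-1}BAS$ is a Euclidean isometry. Hence $J=AS$ is injective, and
$\psi_i(Ja)=s\langle b_i,a\rangle$ with vectors $b_i$ as in Lemma 9. We have
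$\sum_i\|b_i\|_2^2=r$, and therefore $\sum_i\|b_i\|_2\|\psi_i\|\leq\sqrt r$.

Let $E$ be given by Lemma 9, let $X=JE$, and let $g$ be a standard Gaussian vector in $E$. The
covariance of $Sg$ is dominated by the identity, so that $\Bbb E\|Jg\|\leq2/\kappa_n$. For
$f\in X^*$ the functional $f\circ J$ on $E$ has Euclidean norm $\sqrt{\pi/2}\ \Bbb E|f(Jg)|$.
For $y=Ja\in X$ we get by Lemma 9
$$
|f(y)|\leq\sqrt{\frac\pi2}\ \Bbb E|f(Jg)|\,\|a\|_2
\leq\frac C{s\sqrt r}\sum_i\|b_i\|_2\ \Bbb E|f(Jg)||\psi_i(y)| .
$$
Let $K>\lust(X)$. We apply the last inequality to the pairs $f_\nu,y_\nu$ of (1) and obtain
$$
\frac r2\leq\dim X=\sum_\nu f_\nu(y_\nu)\leq
\frac{CK}{s\sqrt r}\ \Bbb E\|Jg\|\sum_i\|b_i\|_2\|\psi_i\|\leq\frac{CK}{s\kappa_n}.
$$
This proves (14).

Finally, let $X$ be a subspace of $Y$ with $\dim X\leq n$. By [Kw], $d(X)$ is at most the product of
the Gaussian type 2 and cotype 2 constants of $X$. By [T], these constants can be computed
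with $\dim X$ vectors, up to an absolute factor. Therefore $d_n\leq C\tau_n\kappa_n$, and
(4) follows from (3) and (14).
\qed
\enddemo

\Refs
\widestnumber\key{G--J--M--R}

\ref\key Ba \by K. Ball \paper Volume ratios and a reverse isoperimetric inequality
\jour J. London Math. Soc. \vol 44 \yr 1991 \pages 351--359 \endref

\ref\key Bo \by A. Borzyszkowski \paper Unconditional decompositions and local unconditional
structures in some subspaces of $L_p$, $1\leq p<2$ \jour Studia Math. \vol 76 \yr 1983
\pages 267--278 \endref

\ref\key B--D \by J. Bretagnolle and D. Dacunha-Castelle \paper Application de l'\'etude de
certaines formes lin\'eaires al\'eatoires au plongement d'espaces de Banach dans des espaces $L^p$
\jour Ann. Sci. \'Ecole Norm. Sup. \vol 2 \yr 1969 \pages 437--480 \endref

\ref\key F--J \by T. Figiel and W. B. Johnson \paper Large subspaces of $l_\infty^n$ and
estimates of the Gordon--Lewis constant \jour Israel J. Math. \vol 37 \yr 1980 \pages 92--112 \endref

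\ref\key F--K--P \by T. Figiel, S. Kwapie\'n and A. Pe\l czy\'nski \paper Sharp estimates for the
constants of local unconditional structure of Minkowski spaces \jour Bull. Acad. Polon. Sci.
\vol 25 \yr 1977 \pages 1221--1226 \endref

\ref\key G--J--M--R \by Y. Gordon, M. Junge, M. Meyer and S. Reisner \paper The GL-l.u.st.
constant and asymmetry of the Kalton--Peck twisted sum in finite dimensions
\paperinfo arXiv:1007.4692 \endref

\ref\key G--L \by Y. Gordon and D. R. Lewis \paper Absolutely summing operators and local
unconditional structures \jour Acta Math. \vol 133 \yr 1974 \pages 27--48 \endref

\ref\key J--L--S \by W. B. Johnson, J. Lindenstrauss and G. Schechtman \paper On the relation
between several notions of unconditional structure \jour Israel J. Math. \vol 37 \yr 1980
\pages 120--129 \endref

\ref\key J--S \by W. B. Johnson and G. Schechtman \paper Finite dimensional subspaces of $L_p$
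\inbook Handbook of the Geometry of Banach Spaces, Vol. 1 \publ North-Holland \yr 2001
\pages 837--870 \endref

\ref\key K--P \by G. Kalachev and P. Panteleev \paper Maximally extendable product codes are good
coboundary expanders \paperinfo arXiv:2501.01411 \endref

\ref\key Ka \by B. S. Kashin \paper Diameters of some finite-dimensional sets and classes of smooth
functions \jour Izv. Akad. Nauk SSSR Ser. Mat. \vol 41 \yr 1977 \pages 334--351 \endref

\ref\key Kas \by M. Kassabov \paper Subspace arrangements and property T
\jour Groups Geom. Dyn. \vol 5 \yr 2011 \pages 445--477 \endref

\ref\key Ke \by T. Ketonen \paper On unconditionality in $L_p$ spaces
\jour Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes \vol 35 \yr 1981 \endref

\ref\key K--T \by R. Komorowski and N. Tomczak-Jaegermann \paper Banach spaces without local
unconditional structure \jour Israel J. Math. \vol 89 \yr 1995 \pages 205--226 \endref

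\ref\key Kw \by S. Kwapie\'n \paper Isomorphic characterizations of inner product spaces by
orthogonal series with vector valued coefficients \jour Studia Math. \vol 44 \yr 1972
\pages 583--595 \endref

\ref\key K--S \by S. Kwapie\'n and C. Sch\"utt \paper Some combinatorial and probabilistic
inequalities and their application to Banach space theory \jour Studia Math. \vol 82 \yr 1985
\pages 91--106 \endref

\ref\key L \by D. R. Lewis \paper Finite dimensional subspaces of $L_p$ \jour Studia Math.
\vol 63 \yr 1978 \pages 207--212 \endref

\ref\key M--V \by S. Mendelson and R. Vershynin \paper Entropy and the combinatorial dimension
\jour Invent. Math. \vol 152 \yr 2003 \pages 37--55
\finalinfo See also Section 4 of their paper Entropy, dimension and the Elton--Pajor theorem,
arXiv:math/0201048 \endref

\ref\key S \by C. Sch\"utt \paper On the embedding of 2-concave Orlicz spaces into $L^1$
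\jour Studia Math. \vol 113 \yr 1995 \pages 73--80 \endref

\ref\key S--T \by S. Szarek and N. Tomczak-Jaegermann \paper On nearly Euclidean decomposition for
some classes of Banach spaces \jour Compositio Math. \vol 40 \yr 1980 \pages 367--385 \endref

\ref\key T \by N. Tomczak-Jaegermann \paper Computing 2-summing norm with few vectors
\jour Ark. Mat. \vol 17 \yr 1979 \pages 273--277 \endref

\endRefs
\enddocument
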